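\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\argmin}{argmin}
\allowdisplaybreaks

\begin{document}

\title{\bf The efficiency bound for policy effects under spillover in a single network}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a policy spills over to neighboring places, the data form one dependent sample, and efficiency theory for independent observations does not apply. We determine the smallest asymptotic mean squared error with which direct, spillover and counterfactual neighborhood effects can be estimated from one network under ignorable adoption. Potential outcomes are arbitrary bounded numbers, with no independence, mixing or stationarity, and adoption may be locally correlated. On every hyperfinite sequence of networks of bounded degree, a class that includes planar maps and lattices, the exact local asymptotic minimax constant is the least variance of an unbiased estimator built from bounded neighborhoods. A single estimator attains this constant at every population without using the assignment probabilities. The geometric condition is necessary: every bounded-degree sequence that is not hyperfinite carries problems in which a nonlocal estimator beats the constant by any prescribed factor. The usual doubly robust estimator is efficient when potential outcomes are independent across units, but it can otherwise lose an unbounded factor.
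\end{abstract}

\section{Introduction}

A local policy is seldom confined to the place that adopts it. After Philadelphia began to tax sweetened beverages, sales fell inside the city and rose just outside it (Roberto et al., 2019). An evaluation must therefore distinguish treated places, their untreated neighbors, and places that the policy does not reach. Lee, Hettinger and Mitra (2023) used these three groups to estimate what a treated place would have experienced had its neighbors been treated too. They identified this effect through an offsetting assumption and showed that a doubly robust difference-in-differences (DiD) estimator is efficient for it.

Their efficiency theorem, like those of Hahn (1998) and Sant'Anna and Zhao (2020), is for independent and identically distributed units, and they list this as the first limitation of their method. The limitation is built into the problem. Adjacent units have dependent exposures because they share neighbors, and they usually share shocks to their outcomes as well. How precisely can a policy effect be estimated from one interconnected population, and which estimator achieves that precision?

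Earlier work answers parts of this question. Efficiency bounds are known for many independent clusters (Park and Kang, 2022; Li and Matsushita, 2026) and for a single network with independent structural errors (van der Laan, 2014). Ogburn et al.\ (2024) extended the validity of the latter estimators to locally dependent errors. Jetsupphasuk, Li and Hudgens (2025) derived an efficient influence function for network DiD in a nonparametric model for the observed data. That model does not impose the restrictions that ignorable adoption and an exposure mapping place on the joint law of different units, and those restrictions are the source of the gains found here. Other papers optimize within families of linear, regression-adjusted or control variate estimators (Sussman and Airoldi, 2017; Lu, Wang and Zhang, 2024; Fan, Leng and Wu, 2025; Zhao, 2026). Kandiros, Harshaw and S\"avje (2026) and Karwa and Airoldi (2026) study risk in the worst case over a global class of outcomes, which does not give the best precision at a particular population. To our knowledge, no exact bound of the latter kind is available for a connected network with unrestricted potential outcomes.

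In this work we find that bound, attain it, and determine the networks on which it is valid. The bound depends on the population only through the empirical distribution of its neighborhoods. It holds for all estimators whenever the network can be cut into bounded pieces by removing a small number of edges per unit, as geographic networks can. On every other bounded-degree sequence of networks it fails for some problem. The closest precedent for this dichotomy is El Alaoui and Montanari (2019), who studied Bayesian recovery of independent vertex labels. They showed that local algorithms are nearly optimal on amenable graphs and can fail on random regular graphs. Our problem has no prior, concerns the constant in a root-$n$ rate, and admits a converse on every non-hyperfinite sequence. Park and Wager (2026) also describe fixed populations through graph limits, in order to prove central limit theorems when degrees grow.

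Section~\ref{sec:setting} gives the setting. Section~\ref{sec:est} states the bound, the estimator and the converse. Section~\ref{sec:ex} evaluates the bound in examples, and Section~\ref{sec:disc} discusses limitations. All proofs are in the Supplementary Materials.

\section{Setting and Target Estimands}\label{sec:setting}

A \emph{network} is a finite graph of degree at most $\Delta$ in which each unit $i$ has a covariate $x_i$ from a fixed finite set. We consider a sequence of known networks $G_n$ with $n$ units, where $n$ may run through any infinite set of integers. The \emph{$r$-ball} of $i$ is the subgraph induced by the units within distance $r$ of $i$, rooted at $i$ and carrying their covariates. A quantity attached to $i$ is \emph{$r$-local} if it is a function of this ball and of the named variables on it. The function must be invariant under isomorphism and the same for all networks. \emph{Local} means $r$-local for some $r$.

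Let $Z_i\in\{0,1\}$ indicate adoption of the policy, and let $Y_i$ be the outcome, scaled to $[0,1]$. In a DiD study, $Y_i$ is the change from the pre-treatment to the post-treatment period. Fix an integer $r_0\ge1$.

\begin{assumption}[Exposure mapping and consistency]\label{as:map}
The exposure $g_i$ is a known $r_0$-local function of $Z$ with values in a finite set $\mathcal E$, and $Y_i=y_i(g_i)$ for fixed potential outcomes $y_i\in[0,1]^{\mathcal E}$.
\end{assumption}

\begin{assumption}[Ignorable, locally dependent adoption]\label{as:assign}
Each $Z_i$ is an $r_0$-local function of i.i.d.\ latent variables attached to the units. This mechanism may be unknown, but it does not depend on $y$.
\end{assumption}

\begin{assumption}[Positivity on a known support]\label{as:pos}
For every set $S$ of units, the possible values of $(Z_i)_{i\in S}$ are known, and each has probability at least $p_0^{|S|}$, for a known $p_0>0$.
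\end{assumption}

We call $y=(y_i)$ a \emph{population}. Unless stated otherwise, expectations are over $Z$ with $y$ fixed, so the outcomes may follow any spatial pattern. Adoption may depend on the covariates of neighbors and may be correlated between neighbors. Some exposures may be impossible: for example, no treated unit need ever be surrounded by treated units.

\subsection{Target estimand}

Let $\pi_i(e)=\Pr(g_i=e)$. Our target is
\begin{equation}\label{eq:tau}
\tau(y)=\frac1n\sum_{i=1}^n\tau_i,\qquad \tau_i=\sum_{e\in\mathcal E}c_i(e)\,y_i(e),
\end{equation}
where the coefficients $c_i(e)$ are known, $2r_0$-local, and zero when $\pi_i(e)=0$. This covers the exposure contrasts of Aronow and Samii (2017), including direct, spillover and global effects under neighborhood interference.

It also covers the counterfactual effect of Lee, Hettinger and Mitra (2023). In their mapping, an untreated unit has exposure $(0,1)$ if it has a treated neighbor and $(0,0)$ otherwise. A treated unit has exposure $(1,1)$ if all its neighbors are treated and $(1,0)$ otherwise. In a finite population, the offsetting assumption says that $y_i(1,1)-y_i(1,0)$ and $y_i(0,1)-y_i(0,0)$ have the same average in each covariate cell. For given weights $w(x)$ describing the target population, it implies
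\begin{equation}\label{eq:aott}
\frac1n\sum_i w(x_i)\{y_i(1,1)-y_i(0,0)\}
=\frac1n\sum_i w(x_i)\{y_i(1,0)+y_i(0,1)-2y_i(0,0)\}.
\end{equation}
The right side has the form \eqref{eq:tau}.

\subsection{Profiles and local rules}

The \emph{profile} $P_n(y)$ is the law of the network, its covariates and its potential outcomes, viewed from a uniformly chosen unit. Profiles converge when the average over units of every continuous local function of $y$ converges. This is local weak convergence (Benjamini and Schramm, 2001; Aldous and Lyons, 2007), and the space of such laws is compact and metrizable. We call $P$ a \emph{limit profile} if $P_n(y^n)\to P$ for some populations $y^n$. Every sequence of populations has a limit profile along a subsequence.

A \emph{local rule} $t$ is a local function $t_i$ of $(Z,Y)$, continuous in $Y$, with $E t_i=\tau_i$ for every network, population and unit. It may depend on the assignment mechanism and may be nonlinear. One example is the Horvitz--Thompson rule $H_i=c_i(g_i)Y_i/\pi_i(g_i)$. Another is the doubly robust rule with outcome regression $\mu$,
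\begin{equation}\label{eq:dr}
t_i^{\rm dr}=\sum_e c_i(e)\mu(e,x_i)+\frac{c_i(g_i)}{\pi_i(g_i)}\{Y_i-\mu(g_i,x_i)\}.
\end{equation}
For any local rule, $\sum_j\Cov(t_i,t_j)$ is a continuous local function of $y$. Write $v(t,P)$ for its mean under $P$, so that $n\Var(n^{-1}\sum_it_i)=v(t,P_n(y))$. Define
\begin{equation}\label{eq:V}
V(P)=\inf_{t\text{ a local rule}}v(t,P).
\end{equation}

Our last assumption concerns the graph alone. Given a partition of the units into \emph{blocks}, an edge is \emph{cut} if it joins different blocks.

\begin{assumption}[Hyperfiniteness]\label{as:hyp}
For every $\varepsilon>0$ there is a $K$ such that each $G_n$ has a partition into blocks of at most $K$ units with at most $\varepsilon n$ cut edges.
\end{assumption}

This holds for planar graphs of bounded degree and for graphs of uniformly subexponential growth (Lipton and Tarjan, 1980; Elek, 2012). It therefore covers maps of adjacent regions, lattices, and locations of bounded density in Euclidean space that are linked within a fixed distance.

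\section{Estimators}\label{sec:est}

\subsection{The efficiency bound}

For a set $U$ of profiles, let
\[
R_n(T,U)=\sup_{y:\,P_n(y)\in U}nE\{T-\tau(y)\}^2,\qquad R_n(U)=\inf_TR_n(T,U).
\]
The infimum is over all estimators. They may be biased, randomized or nonlocal, and may use both $U$ and the assignment mechanism.

\begin{theorem}\label{thm:lower}
Under Assumptions~\ref{as:map}--\ref{as:hyp}, for every limit profile $P$ and every neighborhood $U$ of $P$,
\[
\liminf_{n\to\infty}R_n(U)\ge V(P).
\]
\end{theorem}

The proof cuts the network by a local randomized procedure and redraws the outcomes independently in each block. This changes the profile very little, however dependent the original outcomes were. The best estimator for the resulting blocks, averaged over the random cuts, is a local rule. Its variance therefore cannot be much below $V(P)$.

\subsection{An efficient estimator}\label{sec:construct}

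Consider a partition with the units of each block put in some order. The \emph{rim} of a block consists of its units that have a neighbor outside it. The \emph{depth} of a unit is its distance to the rim within the block, possibly infinite. The \emph{type} of a block records its ordered graph, covariates and rim. Its \emph{pattern} is the vector of treatments of its units of depth at least $r_0$. Units of depth at least $2r_0$ are \emph{interior}.

A unit of depth at least $r$ has its whole $r$-ball in its block. Hence different blocks have independent patterns, and blocks of type $k$ have a common pattern distribution $p_k$ with known support $\mathcal Z_k$. The type and pattern determine all interior exposures. For a block $B$, let $y_B$ collect its interior potential outcomes, let $y_B^z$ be those revealed by pattern $z$, and let $\tau_B$ be the sum of $\tau_i$ over its interior.

Fix an integer $\ell\ge1$ and any partition, chosen without the data, with at most $n/\ell$ cut edges and blocks of at most $K_\ell$ units. For a given type, let $\phi$ be the vector of all monomials in the interior outcomes with exponents in $\{0,\dots,\ell\}$. Define
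\[
\mathcal A_k=\Big\{a=(a_z)_{z\in\mathcal Z_k}:\ \sum_{z}a_z^{\top}\phi(y_B^z)=\tau_B\ \text{ for all }y_B\Big\}.
\]
This known affine space lists the ways to split the block's effect into polynomial pieces, each observable under one pattern. It is nonempty, since each term $c_i(e)y_i(e)$ can be allotted to a pattern that reveals it.

Suppose there are $m_k$ blocks of type $k$, of which $m_{kz}$ have pattern $z$. Among the latter, let $\bar\phi_{kz}$ and $\hat\Sigma_{kz}$ be the empirical mean and covariance of $\phi$, with divisor $m_{kz}$. Choose the split by minimizing a penalized Neyman variance:
\[
\hat a_k=\argmin_{a\in\mathcal A_k}\Big\{\hat J_k(a)+\frac{|a|^2}{\ell K_\ell}\Big\},\qquad
\hat J_k(a)=\sum_z\frac{m_k}{m_{kz}}\,a_z^{\top}\hat\Sigma_{kz}a_z .
\]
For a non-interior unit $i$, let $\bar Y_i(e)$ be the mean outcome of the non-interior units that have exposure $e$ and a $2r_0$-ball isomorphic to that of $i$. An empty mean is zero. Set
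\begin{equation}\label{eq:est}
\hat\tau=\frac1n\Big\{\sum_km_k\sum_z\hat a_{kz}^{\top}\bar\phi_{kz}
+\sum_{i\text{ not interior}}\sum_ec_i(e)\bar Y_i(e)\Big\},\qquad
\hat\sigma^2=\frac1n\sum_km_k\hat J_k(\hat a_k),
\end{equation}
omitting any type for which some $m_{kz}=0$. No assignment probability enters these formulas.

\begin{theorem}\label{thm:upper}
Under Assumptions~\ref{as:map}--\ref{as:hyp}, there is a deterministic sequence $\ell=\ell_n\to\infty$ for which the following hold.
\begin{enumerate}
\item[(a)] For every local rule $t$,
\[
\limsup_{n\to\infty}\ \sup_y\big[nE\{\hat\tau-\tau(y)\}^2-v(t,P_n(y))\big]\le0 .
\]
\item[(b)] For any populations $y^n$ such that $\sigma_n^2=nE\{\hat\tau-\tau(y^n)\}^2$ is bounded away from zero,
\[
\sqrt n\{\hat\tau-\tau(y^n)\}/\sigma_n\longrightarrow N(0,1),\qquad \hat\sigma^2\ge\sigma_n^2-o_P(1).
\]
In particular, Wald intervals based on $\hat\sigma$ have at least nominal asymptotic coverage.
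\end{enumerate}
\end{theorem}

The two theorems identify the exact constant.

\begin{corollary}\label{cor:exact}
Under Assumptions~\ref{as:map}--\ref{as:hyp}, at every limit profile $P$,
\[
\inf_U\liminf_{n\to\infty}R_n(U)=\inf_U\limsup_{n\to\infty}R_n(\hat\tau,U)=V(P),
\]
where $U$ ranges over neighborhoods of $P$. Moreover, if $U_0$ is the set of all profiles, then $R_n(\hat\tau,U_0)-R_n(U_0)\to0$.
\end{corollary}

Thus the same estimator is asymptotically minimax near every population and over all populations. Knowledge of the assignment probabilities gives no first-order advantage.

\subsection{Necessity of hyperfiniteness}

\begin{theorem}\label{thm:converse}
Let $(G_n)$ be any sequence of graphs of degree at most $\Delta$ that is not hyperfinite, and let $\eta>0$. Along a subsequence, there are covariates, a problem satisfying Assumptions~\ref{as:map}--\ref{as:pos}, a limit profile $P$ with $V(P)>0$, and a neighborhood $U$ of $P$ such that
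\[
\limsup_{n\to\infty}R_n(U)\le\eta\,V(P).
\]
One may take independent fair coin flips for $Z$ and $g_i=Z_i$.
\end{theorem}

Consequently, \eqref{eq:V} is the efficiency bound for all problems, along all subsequences, if and only if the graphs are hyperfinite. Without hyperfiniteness, there are populations whose missing outcomes can be predicted from the whole network but not from any bounded part of it.

\section{Examples}\label{sec:ex}

We now evaluate the bound for three randomly generated populations. In each case the profile converges in probability to a limit $P$.

\begin{proposition}\label{prop:ex}
\begin{enumerate}
\item[(a)] \emph{Independent outcomes.} Suppose that the networks converge locally and the $y_i$ are independent, with laws depending only on $x_i$. Let $y_i(e)$ have mean $\mu(e,x_i)$ and variance $\sigma^2(e,x_i)$. Then $t^{\rm dr}$ attains
\[
V(P)=\lim_{n\to\infty}\frac1n\sum_i\Big\{\sum_{e:\,\pi_i(e)>0}\frac{c_i(e)^2\sigma^2(e,x_i)}{\pi_i(e)}-\Var(\tau_i)\Big\}.
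\]
\item[(b)] \emph{Spatially correlated outcomes.} Let $G_n$ be a path with constant covariates and i.i.d.\ nondegenerate treatments. Take the right side of \eqref{eq:aott} as the target, with $w=1$. For each $e$, independently, let $(y_i(e))_i$ be a stationary symmetric Markov chain on $\{0,1\}$ with correlations $\exp(-\kappa|i-j|)$, where $\kappa>0$. On the infinite line, let $\pi(e)$ be the exposure probability, and let $L_e$ be the distance from a unit with exposure $e$ to the next such unit. Then
\[
V(P)=\frac14\sum_ec(e)^2\Big\{\frac1{\pi(e)\,E\tanh(\kappa L_e/2)}-\coth(\kappa/2)\Big\}.
\]
As $\kappa\to0$, $V(P)=O(\kappa)$, while $v(t^{\rm dr},P)$ with the true $\mu$ has a positive limit.
\item[(c)] \emph{Nonlinear dependence.} For every $N=2^d-1\ge3$, there are a hyperfinite problem and a limit profile such that every local rule affine in $Y$ has $v(t,P)\ge1/4$, while $V(P)\le(N/4)(3/4)^{(N-1)/2}$.
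\end{enumerate}
\end{proposition}

Part (a) recovers the finite-population form of the classical bound, so dependence among exposures alone does not make the doubly robust estimator inefficient. Part (b) shows that spatial correlation in outcomes can, even when both nuisance functions are correct. Part (c) shows that reweighting the outcomes does not always repair the loss.

\section{Discussion}\label{sec:disc}

For geographic policy evaluation, efficiency has a local description even when outcomes are dependent over long distances. The gain over the doubly robust estimator comes from using the observed outcomes of nearby units to learn about missing potential outcomes, while retaining unbiasedness at every population.

There are several limitations. In a DiD study, Assumption~\ref{as:assign} leaves outcome levels unrestricted but makes adoption ignorable for outcome changes, which is stronger than parallel trends in means. The causal reading of \eqref{eq:aott} still needs the offsetting assumption. Our asymptotics require many adopting places, so they do not cover a study of one treated city. We also assume discrete covariates, bounded degree, and a known finite range of spillover.

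Finally, the number of patterns grows exponentially with block size, and $\ell_n$ must grow very slowly. Estimator \eqref{eq:est} shows that the bound is attainable, but we make no claim about its performance in moderate samples. Its variance estimator can be quite conservative when effects vary between blocks. Finding simple estimators that come close to $V(P)$ is the natural next step.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Aldous, D. and Lyons, R. (2007). Processes on unimodular random networks. \emph{Electron. J. Probab.} 12, 1454--1508.

Aronow, P. M. and Samii, C. (2017). Estimating average causal effects under general interference, with application to a social network experiment. \emph{Ann. Appl. Stat.} 11, 1912--1947.

Bartholdi, L. (2019). Amenability of groups is characterized by Myhill's theorem (with an appendix by D. Kielak). \emph{J. Eur. Math. Soc.} 21, 3191--3197.

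Benjamini, I. and Schramm, O. (2001). Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.} 6, no.~23.

Chamberlain, G. (1987). Asymptotic efficiency in estimation with conditional moment restrictions. \emph{J. Econometrics} 34, 305--334.

El Alaoui, A. and Montanari, A. (2019). On the computational tractability of statistical estimation on amenable graphs. arXiv:1904.03313.

Elek, G. (2012). Finite graphs and amenability. arXiv:1204.0449.

Fan, X., Leng, C. and Wu, W. (2025). Causal inference under interference: regression adjustment and optimality. arXiv:2502.06008.

Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1, 59--79.

Hahn, J. (1998). On the role of the propensity score in efficient semiparametric estimation of average treatment effects. \emph{Econometrica} 66, 315--331.

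Hassidim, A., Kelner, J. A., Nguyen, H. N. and Onak, K. (2009). Local graph partitions for approximation and testing. \emph{Proc. 50th IEEE FOCS}, 22--31.

Jetsupphasuk, M., Li, D. and Hudgens, M. G. (2025). Efficient nonparametric estimation with difference-in-differences in the presence of network dependence and interference. arXiv:2502.03414.

Kandiros, V., Harshaw, C. and S\"avje, F. (2026). A design-based minimax theory for network experiments. arXiv:2608.04909.

Karwa, V. and Airoldi, E. M. (2026). Minimax designs and estimators for causal inference under network interference. arXiv:2611.08560.

Lee, Y., Hettinger, G. and Mitra, N. (2023). Policy effect evaluation under counterfactual neighborhood interventions in the presence of spillover. arXiv:2303.06227.

Li, J. and Matsushita, Y. (2026). Efficient difference-in-differences estimation under partial interference with incremental propensity score policies. arXiv:2607.19925.

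Lipton, R. J. and Tarjan, R. E. (1980). Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9, 615--627.

Lu, X., Wang, Y. and Zhang, Z. (2024). Adjusting auxiliary variables under approximate neighborhood interference. arXiv:2411.19789.

Ogburn, E. L., Sofrygin, O., D\'iaz, I. and van der Laan, M. J. (2024). Causal inference for social network data. \emph{J. Amer. Statist. Assoc.} 119, 597--611.

Ornstein, D. S. and Weiss, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. \emph{J. Analyse Math.} 48, 1--141.

Park, B. and Wager, S. (2026). Treatment effect estimation under convergent network interference. arXiv:2603.25032.

Park, C. and Kang, H. (2022). Efficient semiparametric estimation of network treatment effects under partial interference. \emph{Biometrika} 109, 1015--1031.

Roberto, C. A. et al. (2019). Association of a beverage tax on sugar-sweetened and artificially sweetened beverages with changes in beverage prices and sales at chain retailers in a large urban setting. \emph{JAMA} 321, 1799--1810.

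Robins, J. M., Rotnitzky, A. and Zhao, L. P. (1994). Estimation of regression coefficients when some regressors are not always observed. \emph{J. Amer. Statist. Assoc.} 89, 846--866.

Sant'Anna, P. H. C. and Zhao, J. (2020). Doubly robust difference-in-differences estimators. \emph{J. Econometrics} 219, 101--122.

Sussman, D. L. and Airoldi, E. M. (2017). Elements of estimation theory for causal effects in the presence of network interference. arXiv:1702.03578.

van der Laan, M. J. (2014). Causal inference for a population of causally connected units. \emph{J. Causal Inference} 2, 13--74.

Wager, S., Du, W., Taylor, J. and Tibshirani, R. J. (2016). High-dimensional regression adjustments in randomized experiments. \emph{Proc. Natl. Acad. Sci.} 113, 12673--12678.

Zhao, J. (2026). Optimal control variates for survey sampling and causal inference. arXiv:2608.15333.
\par}

\newpage
\setcounter{section}{0}\setcounter{equation}{0}
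\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}{\Large Supplementary Materials}\end{center}

\section{Proofs}

A constant $C$ depends only on the fixed ingredients of Assumptions~\ref{as:map}--\ref{as:pos} and \eqref{eq:tau}. A subscript indicates further dependence. No constant depends on $n$ or $y$.

\subsection{Preliminaries}

We use three elementary facts.

\emph{Counting.} An $r$-ball has at most $(\Delta+1)^r$ units. Hence a partition with $q$ cut edges has at most $2q(\Delta+1)^r$ units of depth less than $r$.

\emph{Local sums.} If $|X_i|\le b$ and $X_i$ depends only on the latent variables within distance $r$ of $i$, then for every set $S$,
\begin{equation}\label{eq:localvar}
\Var\Big(\sum_{i\in S}X_i\Big)\le(\Delta+1)^{2r}b^2|S|.
\end{equation}

\emph{Smoothing.} To \emph{round} a vector in a unit cube, replace each coordinate $v$ independently by $\mathrm{Bin}(M,v)/M$. We denote the result by a tilde. For a function $u$ of treatments and observed outcomes, define $\bar u(z,v)=E\,u(z,\tilde v)$, which is a Bernstein polynomial in $v$. Rounding preserves means and commutes with selecting the coordinates revealed by $z$. Therefore, if $u$ is unbiased for a linear function of $y$ on the grid $\{0,1/M,\dots,1\}$, then $\bar u$ is unbiased for it on the whole cube. Jensen's inequality gives
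\begin{equation}\label{eq:round}
\Var(\bar u\mid y)\le E\{\Var(u\mid\tilde y)\mid y\}.
\end{equation}
If $u$ is continuous, then $\bar u\to u$ uniformly as $M\to\infty$.

The next lemma is a version of the partitioning theorem of Hassidim et al.\ (2009). We include a proof.

\begin{lemma}\label{lem:part}
Under Assumption~\ref{as:hyp}, for every $\varepsilon>0$ there is a randomized procedure, defined on all networks, that returns ordered blocks of bounded size and has two properties. The block containing $i$ is determined, invariantly under isomorphism, by a ball of fixed radius about $i$ and independent random variables attached to subsets of that ball. On every $G_n$, the expected number of cut edges is at most $\varepsilon n$.
\end{lemma}

\begin{proof}
Let $\delta=\varepsilon/(1+2\Delta)$. Choose $K$ so that each $G_n$ has a reference partition with blocks of at most $K$ units and at most $\delta^2n/4$ cut edges. A connected set of at most $K$ units meets at most $D=D(\Delta,K)$ such sets, counting itself.

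Let $W$ be the set of unassigned units, initially all of them. A \emph{candidate} is a nonempty connected $S\subseteq W$ with $|S|\le K$ and at most $\delta|S|$ edges to $W\setminus S$. In each round, the candidates draw independent uniform scores. A candidate becomes a block if its score exceeds those of all other candidates that meet it. After $L=\lceil2D/\delta^2\rceil$ rounds, the remaining units become singletons. Order each block by independent uniform labels. Each round uses information within distance $2K$, so the procedure is local. The blocks formed during the rounds cut at most $\delta n$ edges in total.

Suppose $|W|\ge\delta n$. Intersect the reference blocks with $W$ and split them into connected pieces. The numbers of edges from these pieces to the rest of $W$ sum to at most $\delta^2n/2$. The pieces that are not candidates therefore contain at most $\delta n/2$ units. The others are disjoint, contain at least $\delta n/2$ units, and are each selected with probability at least $1/D$. So the round assigns at least $\delta n/(2D)$ units in expectation.

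Since $W$ decreases and only $n$ units can be assigned, the final $W$ satisfies $\Pr(|W|\ge\delta n)\le2D/(\delta L)\le\delta$. Thus $E|W|\le2\delta n$, and the singletons cut at most $2\Delta\delta n$ further edges in expectation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

The argument for independent blocks combines multinomial approximation (Chamberlain, 1987), the missing-data projection of Robins, Rotnitzky and Zhao (1994), and the van Trees inequality (Gill and Levit, 1995). We derive what we need from each.

Let $P_n(y^n)\to P$. There are $\delta>0$ and finitely many continuous $r$-local functions $F_j$ of $y$, with $|F_j|\le1$, such that $U$ contains every $P'$ with $\max_j|\int F_j\,dP'-\int F_j\,dP|<6\delta$. Take any $\varepsilon>0$ with $2\varepsilon(\Delta+1)^{2r_0+r}<\delta$. Let $\mathcal B$ be the random partition of Lemma~\ref{lem:part}. It has finitely many possible block types.

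\medskip\noindent\emph{Step 1: laws of the blocks.}
For continuous $\Phi$, the quantity $n^{-1}E_{\mathcal B}\sum_{B\text{ of type }k}\Phi(y_B)$ is the average of a continuous local function, as we see by charging each block to its first unit. It therefore converges along $y^n$. By the Riesz representation theorem, the limit is $\lambda_k\int\Phi\,dQ_k$ for some $\lambda_k\ge0$ and probability law $Q_k$. When $\lambda_k=0$, choose $Q_k$ arbitrarily.

The number $m_k$ of blocks of type $k$ has variance $O(n)$ by locality. We may therefore fix deterministic partitions $\mathcal B_n$ with $m_k/n\to\lambda_k$ for all $k$.

Let $\Phi_{jk}(y_B)$ be the sum of $F_j$ over the units of depth at least $2r_0+r$ in a block of type $k$. This is a function of $y_B$, because the $r$-balls of these units are interior. The fraction of other units is determined by the type counts. By the counting bound, its limit is less than $\delta$, both in expectation under $\mathcal B$ and along $\mathcal B_n$. In particular,
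\begin{equation}\label{eq:close}
\Big|\int F_j\,dP-\sum_k\lambda_k\int\Phi_{jk}\,dQ_k\Big|<\delta .
\end{equation}
Let $\tilde Q_k$ be the law of a rounded draw from $Q_k$, and put $q_k=(1-\eta)\tilde Q_k+\eta\,\mathrm{Unif}$, where $\mathrm{Unif}$ is uniform on the grid. Take $M$ large and $\eta>0$ small enough that replacing $Q_k$ by $q_k$ changes each sum in \eqref{eq:close} by less than $\delta$.

\medskip\noindent\emph{Step 2: comparison with $V(P)$.}
For one block of type $k$, draw $y_B\sim q_k$ and $z\sim p_k$ independently, and let $O=(z,y_B^z)$. Among the functions $u(O)$ with $E(u\mid y_B)=\tau_B$, let $u_k$ minimize $Eu^2$. The class is nonempty because it contains $H_B$, the sum of $H_i$ over the interior. As $q_k$ has full support, $u_k$ is unbiased on the whole grid. Put
\[
b_k=E(u_k-\tau_B)^2,\qquad b=\sum_k\lambda_kb_k .
\]
By \eqref{eq:round}, $\int\Var(\bar u_k\mid y_B)\,dQ_k\le b_k/(1-\eta)$.

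Write $\bar u_B$ for $\bar u_k$ applied to a block $B$ of type $k$, and $B(i)$ for the block containing $i$. Define
\[
t_i=H_i+E_{\mathcal B}\Big\{\frac{\bar u_{B(i)}-H_{B(i)}}{|B(i)|}\Big\}.
\]
This is local by Lemma~\ref{lem:part}, continuous in $Y$, and unbiased for $\tau_i$. It is thus a local rule. Moreover,
\[
\sum_i(t_i-\tau_i)=E_{\mathcal B}\Big\{\sum_B(\bar u_B-\tau_B)+\sum_{i\text{ not interior}}(H_i-\tau_i)\Big\}.
\]
Given $\mathcal B$, the first sum has independent centered terms. The second has mean square at most $C\varepsilon n$ on average over $\mathcal B$, by \eqref{eq:localvar}. The inequalities of Jensen and Minkowski, applied along $y^n$, give
\begin{equation}\label{eq:compare}
\sqrt{V(P)}\le\sqrt{v(t,P)}\le\sqrt{b/(1-\eta)}+C\sqrt\varepsilon .
\end{equation}

\medskip\noindent\emph{Step 3: a least favorable direction.}
In the finite probability space of Step 2, the map $u\mapsto E(u\mid y_B)$ has adjoint $f\mapsto E(f\mid O)$. A minimum-norm solution lies in the range of the adjoint, so $u_k=E(f_k\mid O)$ for some $f_k(y_B)$. Let $h_k=f_k-\tau_B$. Then $Eh_k=0$ and $E(h_k\mid O)=u_k-E(\tau_B\mid O)$. Define
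\[
s_k=E\{E(h_k\mid O)^2\},\qquad d_k=E\Var(\tau_B\mid O).
\]
The decomposition $u_k-\tau_B=E(h_k\mid O)-\{\tau_B-E(\tau_B\mid O)\}$ is orthogonal. Also, $E(\tau_Bh_k)=E(u_kh_k)=E\{u_kE(h_k\mid O)\}$. These two facts give
\begin{equation}\label{eq:ident}
b_k=s_k+d_k,\qquad E\Cov(\tau_B,h_k\mid O)=s_k .
\end{equation}

\medskip\noindent\emph{Step 4: the prior.}
Draw $\theta$ from the density $\rho(\theta)=\theta_0^{-1}\cos^2\{\pi\theta/(2\theta_0)\}$ on $[-\theta_0,\theta_0]$. Given $\theta$, draw the $y_B$ for $B\in\mathcal B_n$ independently, using the law $(1+\theta h_k)q_k$ for type $k$. Set all non-interior potential outcomes to zero. Take $\theta_0$ small enough that $|\theta h_k|\le1/2$ and that this tilt changes each sum in \eqref{eq:close} by less than a further $\delta$.

By Hoeffding's inequality, each $n^{-1}\sum_B\Phi_{jk}(y_B)$ is within $\delta$ of its conditional mean, except with probability exponentially small in $n$, uniformly in $\theta$. Outside this event, $|\int F_j\,dP_n(y)-\int F_j\,dP|\le5\delta+o(1)$ for all $j$. So the prior probability of $P_n(y)\notin U$ is exponentially small. Truncating an estimator to the bounded range of $\tau$ does not increase its risk. It follows that $R_n(U)$ is at least $n$ times the Bayes risk, minus $o(1)$.

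\medskip\noindent\emph{Step 5: the Bayes risk.}
Expectations now include the prior. We may assume that the estimator $T$ is not randomized. Let $\psi=\sum_BE_\theta(\tau_B\mid O_B)$. Given $\theta$ and the data, the $y_B$ are independent, so
\[
E(nT-n\tau)^2=\sum_BE\Var_\theta(\tau_B\mid O_B)+E(nT-\psi)^2 .
\]
The joint density of $\theta$ and the data depends on $\theta$ only through the factor $\rho(\theta)\prod_B\{1+\theta E_0(h_k\mid O_B)\}$, where $E_0$ refers to $\theta=0$. Let $S$ be its logarithmic derivative. Integration by parts gives $E\{(nT-\psi)S\}=E\,\partial_\theta\psi$, and hence
\[
E(nT-\psi)^2\ge(E\,\partial_\theta\psi)^2/ES^2 .
\]
The block scores are independent and centered given $\theta$, and $\rho$ has Fisher information $\pi^2/\theta_0^2$. Therefore
\[
ES^2=\frac{\pi^2}{\theta_0^2}+\sum_BE\frac{E_0(h_k\mid O_B)^2}{\{1+\theta E_0(h_k\mid O_B)\}^2},\qquad
\partial_\theta\psi=\sum_B\frac{\Cov_0(\tau_B,h_k\mid O_B)}{\{1+\theta E_0(h_k\mid O_B)\}^2}.
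\]
Let $n\to\infty$ and then $\theta_0\to0$. By continuity in $\theta$ and \eqref{eq:ident}, both $ES^2/n$ and $E\,\partial_\theta\psi/n$ tend to $\sum_k\lambda_ks_k$. Thus
\[
\liminf_nR_n(U)\ge\sum_k\lambda_kd_k+\sum_k\lambda_ks_k=b .
\]
If $\sum_k\lambda_ks_k=0$, this follows by simply dropping $E(nT-\psi)^2$. Now apply \eqref{eq:compare}, and let $\eta\to0$ and then $\varepsilon\to0$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

\noindent\emph{Step 1: blocks of one type.}
Fix $\ell$ and a type with $m\ge1$ blocks, and suppress $k$. Let $\mu_z$ and $\Sigma_z$ be the mean and covariance of $\phi(y_B^z)$ over all $m$ blocks, and let $\bar\tau$ be the mean of $\tau_B$. Every $a\in\mathcal A$ satisfies $\sum_za_z^\top\mu_z=\bar\tau$. Put $J(a)=\sum_za_z^\top\Sigma_za_z/p(z)$ and $\zeta=1/(\ell K_\ell)$, and let $a^\circ$ minimize $J(a)+\zeta|a|^2$ on $\mathcal A$. Comparison with a fixed element of $\mathcal A$ shows that $|a^\circ|\le C_\ell$.

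For a block $B$ with realized pattern $z$, define
\[
D_B=\frac{a_z^{\circ\top}\{\phi(y_B^z)-\mu_z\}}{p(z)}-(\tau_B-\bar\tau).
\]
These variables are independent, centered and bounded by $C_\ell$. Direct calculation gives
\begin{equation}\label{eq:DB}
\sum_BD_B=\sum_z\frac{m_z}{p(z)}a_z^{\circ\top}(\bar\phi_z-\mu_z),\qquad
\sum_B\Var D_B=mJ(a^\circ)-\sum_B(\tau_B-\bar\tau)^2 .
\end{equation}

Let $\Omega$ be the event that $m_z\ge mp(z)/2$ for all $z$. On $\Omega$, the contribution of this type to $n(\hat\tau-\tau)$ equals $\sum_BD_B$ plus
\begin{equation}\label{eq:rem}
m\sum_z\Big\{\hat a_z-\frac{m_z}{mp(z)}a_z^\circ\Big\}^{\!\top}(\bar\phi_z-\mu_z).
\end{equation}
On $\Omega$, the quantities $m_z/m$, $\bar\phi_z$ and $\hat\Sigma_z$ are Lipschitz functions of averages of independent bounded variables. Their deviations from $p(z)$, $\mu_z$ and $\Sigma_z$, restricted to $\Omega$, therefore have $L^4$ norm at most $C_\ell m^{-1/2}$. Let $A$ and $\hat A$ be the positive semidefinite matrices of $J$ and $\hat J$. The first-order conditions give
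\[
(\hat a-a^\circ)^\top(\hat A+\zeta I)(\hat a-a^\circ)=(\hat a-a^\circ)^\top(A-\hat A)a^\circ ,
\]
so $|\hat a-a^\circ|\le\zeta^{-1}\|\hat A-A\|\,|a^\circ|$. Both factors in \eqref{eq:rem} thus have $L^4$ norm at most $C_\ell m^{-1/2}$ on $\Omega$.

The complement of $\Omega$ has probability at most $C_\ell\exp(-m/C_\ell)$. On it, either the type is omitted, or comparison with a fixed element of $\mathcal A$ gives $\hat J(\hat a)+\zeta|\hat a|^2\le C_\ell m$. Altogether, the contribution of the type differs from $\sum_BD_B$ by at most $C_\ell$ in $L^2$. The same bounds, with $\hat J(\hat a)=0$ for an omitted type, give
\begin{equation}\label{eq:Jhat}
E|m\hat J(\hat a)-mJ(a^\circ)|\le C_\ell\sqrt m .
\end{equation}

\medskip\noindent\emph{Step 2: non-interior units.}
Consider a class of $m$ non-interior units with isomorphic $2r_0$-balls, and an exposure $e$ with common probability $\pi>0$. Assumption~\ref{as:pos} gives $\pi\ge1/C$. Let $\bar y$ be the class mean of $y_i(e)$ and let $N$ count its units with exposure $e$. When $N>0$, the error of their mean outcome is
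\[
N^{-1}\sum_i\{I(g_i=e)-\pi\}\{y_i(e)-\bar y\}.
\]
By \eqref{eq:localvar}, the sum has mean square at most $Cm$, and $\Pr(N<m\pi/2)\le C/m$. The error never exceeds one, so $m$ times the error has $L^2$ norm at most $C\sqrt m$.

There are at most $C$ classes, $Cn/\ell$ non-interior units, and $C_\ell$ block types. Hence
\begin{equation}\label{eq:expand}
\Big\|n(\hat\tau-\tau)-\sum_BD_B\Big\|_{L^2}\le C\sqrt{n/\ell}+C_\ell .
\end{equation}
Choose $\ell_n\to\infty$ so slowly that all the constants $C_{\ell_n}$ above, summed over types, are eventually at most $n^{1/4}$. The right side of \eqref{eq:expand} is then $o(\sqrt n)$, uniformly in $y$. Write $s_n^2=n^{-1}\sum_B\Var D_B$.

\medskip\noindent\emph{Step 3: comparison with a local rule.}
Smoothing approximates any local rule uniformly by polynomial local rules of the same radius. It therefore approximates $v(t,\cdot)$ uniformly. So it suffices to prove (a) for a polynomial rule $t$ of radius $r$. Take $\ell$ at least its degree.

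Call a unit \emph{deep} if its depth is at least $2r_0+r$. Let $u_B$ be the sum of $t_i$ over the deep units of $B$, plus the sum of $H_i$ over its other interior units. Then $u_B$ is unbiased for $\tau_B$. Under pattern $z$ it equals $a_z^\top\phi(y_B^z)/p(z)$, for a vector $a$ depending only on the type. Unbiasedness means that $a\in\mathcal A$. Since $u_B$ sums at most $|B|$ polynomials from a fixed finite family, $|a|\le C_t|B|$. Within one type,
\[
\sum_B\Var u_B=mJ(a)+m\sum_z\frac{(a_z^\top\mu_z)^2}{p(z)}-\sum_B\tau_B^2
\ \ge\ mJ(a)-\sum_B(\tau_B-\bar\tau)^2,
\]
by the Cauchy--Schwarz inequality. Also $J(a^\circ)\le J(a)+\zeta|a|^2$. Summing over types, and using \eqref{eq:DB} and $\sum_B|B|^2\le K_\ell n$, gives
\[
ns_n^2\le\Var\Big(\sum_Bu_B\Big)+C_tn/\ell .
\]
The sums $\sum_Bu_B$ and $\sum_it_i$ differ only in the terms of at most $C_tn/\ell$ units. By \eqref{eq:localvar}, their difference has variance at most $C_tn/\ell$. As $v(t,\cdot)$ is bounded,
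\[
s_n^2\le v(t,P_n(y))+C_t\ell^{-1/2}.
\]
In particular, $s_n^2$ is uniformly bounded. By \eqref{eq:expand}, $nE(\hat\tau-\tau)^2=s_n^2+o(1)$ uniformly in $y$, which proves (a).

\medskip\noindent\emph{Step 4: normality.}
The $D_B$ are independent and bounded by $n^{1/4}$. If $\sigma_n^2$ is bounded away from zero, then so is $s_n^2$ for large $n$, and Lindeberg's theorem with \eqref{eq:expand} gives the normal limit. Finally, \eqref{eq:Jhat} and \eqref{eq:DB} show that
\[
\hat\sigma^2=n^{-1}\sum_km_kJ_k(a_k^\circ)+o_P(1)\ge s_n^2-o_P(1).
\]
This proves (b). \qed

\subsection{Proof of Corollary~\ref{cor:exact}}

Given $\delta>0$, choose a local rule with $v(t,P)<V(P)+\delta$. The set $U=\{P':v(t,P')<V(P)+\delta\}$ is a neighborhood of $P$, and Theorem~\ref{thm:upper}(a) gives $\limsup_nR_n(\hat\tau,U)\le V(P)+\delta$. Together with Theorem~\ref{thm:lower}, this proves the first claim.

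For the second, choose populations $y^n$ that attain $R_n(\hat\tau,U_0)$ to within $o(1)$. Every subsequence has a further subsequence along which their profiles converge to some $P$. Along it, the two theorems give $\limsup R_n(\hat\tau,U_0)\le V(P)\le\liminf R_n(U_0)$. \qed

\subsection{Proof of Theorem~\ref{thm:converse}}

We construct outcomes that are parities of a small number of bits but are unpredictable locally. The idea that nonamenability allows such compression goes back to Ornstein and Weiss (1987); see also Bartholdi (2019).

\medskip\noindent\emph{Step 1: an expanding subset.}
There are $\varepsilon>0$, a subsequence, and $K_n\to\infty$ such that every partition of $G_n$ into blocks of at most $K_n$ units cuts more than $\varepsilon n$ edges. Put $\delta=\varepsilon/(\Delta+1)$. Starting from all units, repeatedly remove a nonempty set $S$ of at most $K_n$ units with fewer than $\delta|S|$ edges to the other remaining units. Let $W$ be what is left when no such set exists. The removed sets and the singletons of $W$ cut at most $\delta n+\Delta|W|$ edges, so $|W|>\delta n$. Pass to a subsequence with $|W|/n\to w>0$.

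For an integer $L$, put $\Lambda=(\Delta+1)^L$. For $A\subseteq W$, let $N(A)$ be the set of units within distance $L$ of $A$ in the graph induced on $W$. Every $S\subseteq W$ with $|S|\le K_n$ has at least $\delta|S|/\Delta$ neighbors in $W\setminus S$. Hence
\[
|N(A)|\ge(1+\delta/\Delta)^L|A|\qquad\text{whenever }|A|\le K_n/\Lambda .
\]

\medskip\noindent\emph{Step 2: the parities.}
Fix $\gamma\in(0,1)$, and let the $Z_i$ be independent fair coin flips. Form $\Gamma\subseteq W$ by including each unit with probability $\gamma$. For $i\in W$, form $S_i\subseteq\Gamma\cap N(\{i\})$ by including each element with probability $1/2$. All these choices are independent. Let $S_A$ be the symmetric difference of the sets $S_i$, $i\in A$.

Say that $i$ and $i'$ \emph{overlap} if $N(\{i\})$ meets $N(\{i'\})$. Call $i$ \emph{bad} if it belongs to a set $A$, connected under overlap and of size at most $K_n/\Lambda$, for which $S_A$ contains no treated unit. For fixed $A$, each element of $N(A)$ is a treated member of $S_A$ with probability $\gamma/4$, independently. The overlap graph has degree at most $\Lambda^2$. By traversing a spanning tree, we see that it has at most $\Lambda^{4q}$ connected sets of size $q$ containing $i$. Thus
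\[
\Pr(i\text{ is bad})\le\sum_{q\ge1}\Big[\Lambda^4\exp\{-\tfrac\gamma4(1+\delta/\Delta)^L\}\Big]^q\le\frac1{16}
\]
for a sufficiently large fixed $L$. By Markov's inequality, we can fix $\Gamma$ and $(S_i)$ so that $|\Gamma|\le3\gamma|W|$ and the expected number of bad units, over $Z$, is at most $|W|/4$.

Color $G_n$ with at most $\Lambda^2$ colors so that distinct units within distance $2L$ have different colors. Let $x_i$ record the color of $i$, whether $i\in W$, and the colors occurring in $S_i$. These covariates take finitely many values and determine $S_i$ locally. Take $g_i=Z_i$ and $\tau=n^{-1}\sum_{i\in W}y_i(1)$.

For $\omega\in\{-1,1\}^\Gamma$, let $\chi_i(\omega)=\prod_{j\in S_i}\omega_j$. Define a population by
\[
y_j(0)=\frac{1+\omega_j}2\quad(j\in\Gamma),\qquad y_i(1)=\frac{1+\chi_i(\omega)}2\quad(i\in W),
\]
with all other potential outcomes zero. Let $\omega$ be uniform. Along a further subsequence, the mean profile converges to some $P$. Averages of local functions have variance $O(1/n)$, so the profile converges to $P$ in probability. In particular, $P$ is a limit profile.

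\medskip\noindent\emph{Step 3: local rules have large variance.}
Let $t$ have radius $r$, and fix $Z$. As a function of $\omega$, each term of the rule depends only on the signs revealed in one $r$-ball. These are the $\chi_l$ of treated $l\in W$ and the $\omega_j$ of untreated $j\in\Gamma$. Its Fourier expansion on $\{-1,1\}^\Gamma$ therefore contains only products of these signs.

Suppose that $i\in W$ is untreated and $\chi_i$ is such a product. Then some $A\ni i$ of size at most $(\Delta+1)^r+1$ has no treated unit in $S_A$. Different overlap components of $A$ contribute disjoint parts of $S_A$, so the component containing $i$ has the same property. For large $n$, the unit $i$ is therefore bad. The same argument with $A=\{i,i'\}$ shows that $i$ is bad if $\chi_i=\chi_{i'}$ for some $i'\ne i$.

Each untreated $i\in W$ that is not bad thus gives a distinct character, with coefficient $1/2$ in $n\tau$ and coefficient zero in $\sum_lt_l$. Parseval's identity yields
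\[
E_\omega E_Z\Big(\sum_lt_l-n\tau\Big)^2\ge\frac14\Big(\frac{|W|}2-\frac{|W|}4\Big).
\]
Dividing by $n$ and taking limits gives $v(t,P)\ge w/16$. Hence $V(P)\ge w/16$.

\medskip\noindent\emph{Step 4: a nonlocal estimator has small risk.}
For an arbitrary population, write $s_i=2y_i(1)-1$ and $o_j=2y_j(0)-1$. The continuous local function
\[
F(i)=I(i\in W)\Big\{\Big|s_i-\prod_{j\in S_i}o_j\Big|+\sum_{j\in S_i}(1-|o_j|)\Big\}
\]
has mean zero under $P$. Let $U=\{P':\int F\,dP'<\gamma w\}$, and put $\mathcal L(\omega)=\sum_{i\in W}|s_i-\chi_i(\omega)|$. If $P_n(y)\in U$, then taking $\omega_j$ to be a sign of $o_j$ shows that $\min_\omega\mathcal L(\omega)\le\gamma wn$.

We use a cross-fitted adjustment, as in Wager et al.\ (2016). Split $W$ into two folds by independent fair coin flips. For each fold, let $\hat\omega$ minimize the sum of $|s_i-\chi_i(\omega)|$ over the treated units of the other fold. Each unit enters this training sum independently with probability $1/4$. Apply Hoeffding's maximal inequality to the deviation of four times this sum from $\mathcal L(\omega)$, over all $2^{|\Gamma|}$ values of $\omega$. This gives
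\[
E\mathcal L(\hat\omega)\le\gamma wn+C_0\sqrt{|W|(|\Gamma|+1)}
\]
for an absolute constant $C_0$. Let $\hat s_i=\chi_i(\hat\omega)$, using the fit for the fold containing $i$, and set
\[
T=\frac1{2n}\sum_{i\in W}\{1+\hat s_i+2Z_i(s_i-\hat s_i)\}.
\]
A fold contributes $\frac12\sum_i(2Z_i-1)(s_i-\hat s_i)$ to $n(T-\tau)$. Given the split and the treatments in the other fold, this contribution is centered and has variance at most $\mathcal L(\hat\omega)/2$. Combining the two folds,
\[
\limsup_nR_n(T,U)\le2(\gamma+C_0\sqrt{3\gamma})\,w\le32(\gamma+C_0\sqrt{3\gamma})\,V(P).
\]
Choosing $\gamma$ small enough completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:ex}}

Expectations here are over both $y$ and $Z$. For a local rule with total $T=\sum_it_i$, unbiasedness gives
\begin{equation}\label{eq:total}
v(t,P)=\lim_nn^{-1}\{\Var T-\Var(n\tau)\}.
\end{equation}

(a) Let $A=\sum_it_i^{\rm dr}$. The value of $E\{(T-A)A\}$ depends only on the law of $(Z,Y)$. This law is unchanged if we make the coordinates of each $y_i$ independent while keeping their marginals. After this change, $A-EA=E(f\mid Z,Y)$, where
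\[
f=\sum_i\sum_{e:\,\pi_i(e)>0}c_i(e)\{y_i(e)-\mu(e,x_i)\}/\pi_i(e).
\]
Since $E(T-A\mid y)=0$, we get $E\{(T-A)A\}=E\{(T-A)f\}=0$. So $\Var T\ge\Var A$. Given $Z$, the residuals in $A$ are independent and centered. Computing $\Var A$ and applying \eqref{eq:total} gives the formula.

(b) Put $s(e)=(2y_i(e)-1)_i$, and let $R$ be its correlation matrix. Let $S_e=\{i:g_i=e\}$, and let $R_e$ be the submatrix of $R$ on $S_e$. The inverse of $R_e$ is tridiagonal, and its row sums are
\[
\alpha_i(e)=\tfrac12\{\tanh(\kappa L_i^-/2)+\tanh(\kappa L_i^+/2)\},\qquad i\in S_e .
\]
Here $L_i^\pm$ are the distances to the adjacent elements of $S_e$, taken to be infinite at the ends. Set $\alpha_i(e)=0$ off $S_e$. The gaps have exponential tails, so
\[
n^{-1}E(\mathbf 1^\top R_e^{-1}\mathbf 1)\longrightarrow I_e:=\pi(e)E\tanh(\kappa L_e/2).
\]
Write $D=\sum_ec(e)^2/(4I_e)$.

By the Markov property and symmetry, the conditional mean of an unobserved $s_i(e)$ is an odd function of at most two observed signs. Such a function is linear, so it equals the best linear predictor. For $f=\sum_ec(e)\mathbf 1^\top R^{-1}s(e)/(2I_e)$, it follows that
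\[
E(f\mid Z,Y)=\sum_e\frac{c(e)}{2I_e}\,\alpha(e)^\top s(e).
\]
This has variance $nD+o(n)$. Its covariance with $T$ is $\Cov(f,T)=\Cov(f,n\tau)=nD$. The Cauchy--Schwarz inequality gives $\Var T\ge nD-o(n)$.

For attainment, define $\alpha_i^r(e)$ by truncating the two gaps at $r$, and let
\[
t_i=\sum_ec(e)\Big\{\frac12+\frac{\alpha_i^r(e)}{E\alpha_i^r(e)}\Big(Y_i-\frac12\Big)\Big\}.
\]
Use $H_i$ instead wherever the $(r+2)$-ball is not that of the infinite line. This is a local rule. As $r\to\infty$, the truncated weights converge in mean square per unit, and the operator norm of $R$ is at most $\coth(\kappa/2)$. Hence $\lim_n\Var(T)/n\to D$. Since $\Var(n\tau)/n\to\frac14\sum_ec(e)^2\coth(\kappa/2)$, the formula follows from \eqref{eq:total}.

Stationarity gives $\pi(e)EL_e=1$. The inequality $\tanh u\ge u-u^3/3$ then gives $1/I_e\le2/\kappa+O(\kappa)$. As $\coth(\kappa/2)\ge2/\kappa$, we obtain $V(P)=O(\kappa)$. On the other hand,
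\[
v(t^{\rm dr},P)=\sum_e\frac{c(e)^2}{4\pi(e)^2}\sum_{|j|\le2}\exp(-\kappa|j|)\Cov\{I(g_0=e),I(g_j=e)\}.
\]
Each inner sum is a limiting variance and so is nonnegative. For $e=(0,0)$, all the covariances are nonnegative, and the one with $j=0$ is positive. The limit as $\kappa\to0$ is therefore positive.

(c) Take disjoint paths of $N$ units. Use the covariates to label the units of each path by the nonzero vectors of $\mathbb F_2^d$. Let the treatments be independent fair coin flips, $g_i=Z_i$, $\tau_i=y_i(1)$ and $y_i(0)=0$. Independently on each path, draw $\omega$ uniformly from $\mathbb F_2^d$ and set $s_i=2y_i(1)-1=(-1)^{\langle\omega,i\rangle}$.

These signs are centered and pairwise uncorrelated. The mean squared error of an affine rule depends only on the first two moments of $y$. It is therefore the same as for independent signs, and (a) gives $v(t,P)\ge1/4$.

The other units on the path of $i$ form $(N-1)/2$ disjoint pairs $\{j,i+j\}$. Let $\hat s_i=(2Y_j-1)(2Y_{i+j}-1)$ for the first fully treated pair in a fixed order, and let $\hat s_i=0$ if there is none. Since $\hat s_i$ does not depend on $Z_i$,
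\[
t_i=\tfrac12\{1+\hat s_i+2Z_i(2Y_i-1-\hat s_i)\}
\]
is unbiased at every population. Using $H_i$ on components that are not such labeled paths makes it a local rule. At our population, $t_i=\tau_i$ unless no pair is fully treated. That event has probability $(3/4)^{(N-1)/2}$, and on it $|t_i-\tau_i|=1/2$. Different paths are independent, so the Cauchy--Schwarz inequality within each path gives $v(t,P)\le(N/4)(3/4)^{(N-1)/2}$. \qed

\end{document}
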